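# Hyperbolic Coxeter groups with intermediate Menger compacta as boundaries.

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Menger compacta $M^n_k$ with $k+2\le n\le 2k$ lie strictly between the Sierpiński compacta and the universal Menger compacta. We exhibit word-hyperbolic Coxeter groups with boundaries $M^4_2$, $M^5_3$ and $M^6_3$. Consequently, every Menger compactum of dimension at most 3 is the boundary of a hyperbolic Coxeter group. The main step is a positional characterization of $M^n_k$, valid for all $k<n$, which carries the Whyburn–Cannon description of Sierpiński compacta over to arbitrary codimension.

## 1. Introduction.

Few explicit spaces of dimension greater than 1 are known to be Gromov boundaries of hyperbolic groups. The standard examples are spheres, Sierpiński compacta, universal Menger compacta [DO], Pontryagin surfaces [Dr] and trees of manifolds [Sw2]; see [DLMR] for a recent account. The second and third items are the two ends of one classical family. This paper concerns the rest of that family.

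**1.1 Definition.** Let $0\le k<n$ and $M_0=[0,1]^n$. Suppose $M_j$ is a union of cubes of side $3^{-j}$. Cut each of these cubes into $3^n$ equal cubes, and keep those which meet its $k$-skeleton. The result is $M_{j+1}$. The *Menger compactum* is $M^n_k=\bigcap_jM_j$.

The space $M^{k+1}_k$ is the $k$-dimensional Sierpiński compactum. Whyburn [Wh] and Cannon [Ca] characterized it by its position in $S^{k+1}$, and Świątkowski [Sw1] used this to realize it as the boundary of right-angled Coxeter groups.

For $n\ge 2k+1$, Bestvina's characterization [Be] shows that $M^n_k$ is the universal Menger compactum $\mu^k$. For $k\le3$, Dymara and Osajda [DO] realized $\mu^k$ as a Gromov boundary. Ma [Ma] and Ma–Zheng [MZ] realized $\mu^2$ and $\mu^3$ as limit sets.

Neither characterization applies in the *intermediate* range $k+2\le n\le 2k$, and to our knowledge no intermediate Menger compactum has been identified as the boundary of a group. These spaces differ from each other and from the two extreme ones. Indeed, $M^n_k$ contains a copy of every compact $k$-dimensional polyhedron in $\mathbb R^n$ [St]. For $n\le 2k+1$ this includes the join of $S^{2k-n}$ with $n-k$ three-point sets, which does not embed in $\mathbb R^{n-1}$ by the van Kampen–Flores argument.

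**1.2 Definition** (the groups). For $n\ge4$, let $W_n$ be the Coxeter group with the linear diagram on $n+2$ nodes and labels $5,3,\dots,3$. Let $W_*$ be the Coxeter group whose diagram is the complete bipartite graph $K_{3,3}$, with three disjoint edges labelled 5 and the other six labelled 3. As usual, nodes not joined by an edge commute.

**1.3 Theorem.** *The groups $W_*$ and $W_n$ act as convex cocompact reflection groups on $\mathbb H^5$ and $\mathbb H^{n+1}$ respectively. In particular they are word-hyperbolic. Their boundaries are*
$$\partial W_*\cong M^4_2,\qquad \partial W_n\cong M^n_3\quad(n\ge4).$$

The intermediate compacta with $k\le3$ are exactly $M^4_2$, $M^5_3$ and $M^6_3$. The Cantor set and the spaces $M^2_1$, $M^3_2$ are boundaries of hyperbolic right-angled Coxeter groups (see [Sw1] for the last two). So are $\mu^1$ and $\mu^2$, by [DO] applied to graph products of copies of $(\mathbb Z/2)^2$. This gives the following.

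**1.4 Corollary.** *Every Menger compactum $M^n_k$ with $k\le3$ is the Gromov boundary of a word-hyperbolic Coxeter group.*

Most of the paper is devoted to recognizing $M^n_k$, and this part works in all dimensions. From now on we put
$$m=n-k-1.$$
A closed set $X\subset S^n$ is *$m$-negligible* if every continuous map of a compact polyhedron of dimension $\le m$ into $S^n$ is a uniform limit of maps missing $X$. Finitely many closed round balls in $S^n$ are *in general position* if some Möbius transformation takes them to hemispheres with linearly independent centres.

**1.5 Theorem.** *Let $0\le k<n$, let $B_1,B_2,\dots$ be closed round balls in $S^n$, and put $X=S^n\setminus\bigcup_j\operatorname{int}B_j$. Suppose that:*

1. *$\operatorname{diam}B_j\to0$;*
2. *any subfamily with a common point has at most $m+1$ members and is in general position;*
3. *$X$ is $m$-negligible.*

*Then $X$ is homeomorphic to $M^n_k$.*

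For $m=0$ the balls are disjoint and have dense union, which is the situation of Whyburn and Cannon. For $m\ge1$ they overlap, and the complement of $X$ is connected. Theorem 1.5 is a special case of Theorem 3.2, where the holes need not be round.

**1.6 Remark.** We do not realize the intermediate compacta with $k\ge4$. Our examples depend on the finite Coxeter groups $H_3$ and $H_4$, which have no analogues of higher rank. They are not right-angled, so they say nothing about Question 4.10 of [Sw1].

The paper is arranged as follows. Section 2 deduces Theorem 1.3 from Theorem 1.5. Section 3 states the general positional characterization and shows that it covers round balls. Section 4 introduces dense towers, which are inverse sequences of manifolds, and presents $M^n_k$ as the limit of one. Section 5 shows that for $n\le2k$ all dense towers have the same limit. The point there is that $n\le 2k$ means $n\ge2m+2$, so the $m$-dimensional cores of the holes can neither knot nor link. Section 6 turns a system of holes into a dense tower by a shrinking argument.

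## 2. The limit sets as complements of round balls.

In this section either $W=W_n$ and $k=3$, or $W=W_*$ and $(n,k)=(4,2)$. We put $c=n-k=m+1$. The limit set of a convex cocompact group is homeomorphic to its Gromov boundary, so Theorem 1.3 follows from Theorem 1.5 and the next result.

**2.1 Proposition.** *$W$ acts on $\mathbb H^{n+1}$ as a convex cocompact reflection group, and its limit set is a set $X$ as in Theorem 1.5.*

The balls will be those dual to the hyperideal vertices of a tiling by simplices. This way of describing limit sets goes back to Maxwell [Mx], and Chen and Labbé [CL] studied it for overlapping balls.

*The simplex.* Let $a=\cos(2\pi/5)$, so that $\cos(\pi/5)=a+\frac12$. Let $J$ denote a square matrix of ones. Equip $\mathbb R^{n+2}$, with basis $e_i$, with the form whose Gram matrix is
$$(1+a)I-aJ\quad\text{for }W_n,\qquad\qquad
\begin{pmatrix}I&-A\\-A&I\end{pmatrix},\ \ A=aI+\tfrac12J,\quad\text{for }W_*.$$
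The eigenvalues are $1+a$ and $1-(n+1)a$ in the first case, and $1\pm a$ and $1\pm(a+\frac32)$ in the second. In both cases the signature is $(n+1,1)$.

The group $W_*$ is generated by the reflections in the $e_i$. The group $W_n$ is generated by the reflections in $e_1,e_2-e_1,\dots,e_{n+2}-e_{n+1}$. Define $\omega_i$ by $\langle\omega_i,e_j\rangle=-\delta_{ij}$, and let $\Delta=\{\sum x_i\omega_i:x_i\ge0\}$. We call the $W$-translates of $\Delta$ *tiles*, and those of the $\omega_i$ *vertices*.

**2.2 Lemma.**

(a) *$\langle\omega_i,\omega_j\rangle<0$ for $i\ne j$.*

(b) *Any $c$ of the $\omega_i$ span a positive definite subspace, and the span of any $c+1$ of them contains a timelike vector.*

(c) *If $x\ne0$ lies in two tiles, then their smallest faces containing $x$ coincide.*

**Proof:** The Gram matrix of the $\omega_i$ is the inverse of that of the $e_i$. For $W_n$ it is a positive multiple of $I-J/\kappa$, where $\kappa=n-\sqrt5$. Since $c<\kappa<c+1$, we get (a) and (b).

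For $W_*$ the inverse has diagonal blocks $(I-A^2)^{-1}$ and off-diagonal blocks $A(I-A^2)^{-1}$. To three decimal places, its diagonal entries are $0.590$ and its other entries are $-0.515$, $-0.379$ and $-0.038$. This gives (a) and the first half of (b). Any three nodes of the diagram generate a finite group, of type $A_1^3$, $A_3$ or $H_3$. So any three $\omega_i$ span the orthogonal complement of a positive definite subspace, which gives the second half.

For (c) we use Tits' theorem [Da, Appendix D]: the closed chamber meets each orbit at most once, and the stabilizer of one of its points is generated by the simple reflections fixing that point. For $W_*$ the chamber is $\Delta$, and (c) follows. For $W_n$ the chamber is $\{0\le x_1\le\dots\le x_{n+2}\}$, and $\Delta$ is the union of its images under permutations of coordinates. If $x\in\Delta\cap w\Delta$, we may therefore assume that $x$ is in the chamber and $wx=x$. Each simple reflection fixing $x$ preserves the smallest face of $\Delta$ containing $x$. Hence so does $w$. ∎

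By (a) and the Perron–Frobenius theorem, the least eigenvalue of the Gram matrix of any set of $\omega_i$ has a positive eigenvector. So each face of $\Delta$ with $c+1$ vertices contains a timelike vector. Likewise, there is a unit timelike vector $o\in\operatorname{int}\Delta$ with $\langle o,\omega_i\rangle<0$ for all $i$.

Let $\mathbb H=\mathbb H^{n+1}$ be the sheet of the hyperboloid containing $o$. All timelike vectors in $\Delta$ point to this sheet. The chamber meets $\mathbb H$ in a Coxeter polyhedron, so $W$ acts properly on $\mathbb H$ and the tiles form a locally finite cover of $\mathbb H$ [Vi].

*The balls.* For a vertex $\omega$, let $H_\omega=\{x\in\mathbb H:\langle x,\omega\rangle\ge0\}$. Let $B_\omega\subset S^n$ be the ideal boundary of this half-space. The *open star* of $\omega$ is the set of $x\in\mathbb H$ whose smallest face has $\omega$ as a vertex.

**2.3 Lemma.** *There is $\varepsilon>0$ such that, for each vertex $\omega$, the set $\{x\in\mathbb H:\langle x,\omega\rangle>-\varepsilon\}$ lies in the open star of $\omega$.*

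**Proof:** A frontier point $x$ of the star lies in a tile with vertex $\omega$, in the face opposite to $\omega$. After a translation, $\omega=\omega_i$ and $x=\sum_{j\ne i}x_j\omega_j$. The sum $\sum x_j$ is bounded away from 0 on $\Delta\cap\mathbb H$, so Lemma 2.2(a) gives $\langle x,\omega\rangle\le-\varepsilon$ for a uniform $\varepsilon$.

The set in question is thus connected and misses the frontier of the star. It also meets the star: the orthogonal projection of $o$ to $\omega_i^\perp$ is a timelike vector $o+s\omega_i$ with $s>0$. ∎

**Proof of Proposition 2.1:** By Lemma 2.3 the half-spaces $H_\omega$ form a locally finite family. This gives condition (1).

Suppose finitely many balls $B_\omega$ contain an ideal point $\xi$. Far along a ray to $\xi$ we have $\langle x,\omega\rangle>-\varepsilon$ for all these $\omega$, so they are vertices of one tile. If there were $c+1$ of them, they would have a timelike positive combination $y$ with $\langle \xi,y\rangle\ge0$. This is impossible, as $\xi$ and $y$ are both future pointing. So there are at most $c$ of them, and they form a basis of a positive definite subspace. This is condition (2).

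Put $Q=\mathbb H\setminus\bigcup\operatorname{int}H_\omega$. This is a $W$-invariant closed convex set, with ideal boundary $X=S^n\setminus\bigcup\operatorname{int}B_\omega$. By Lemma 2.3, $Q\cap\Delta=\mathbb H\cap T$, where
$$T=\{x\in\Delta:\langle x,\omega_i\rangle\le0\text{ for all }i\}.$$
For $0\ne x\in T$ we have $\langle x,x\rangle=\sum x_i\langle x,\omega_i\rangle\le0$. Equality would make the span of $\{\omega_i:x_i>0\}$ degenerate, contrary to Lemma 2.2(b). Hence $Q\cap\Delta$ is a compact polytope, $W$ is convex cocompact, and $X$ is its limit set.

It remains to check (3). The translates of $Q\cap\Delta$ make $Q$ a polyhedral complex. An open cell not contained in $\partial Q$ is open in a face of a tile. That face meets $\mathbb H$, so it has at least $c+1$ vertices, and the cell has dimension at least $c=m+1$.

Let $\alpha:P\to S^n$ with $\dim P\le m$. Let $\alpha_R(p)$ be the point at distance $R$ from $o$ on the ray to $\alpha(p)$. Push $\alpha_R$ off the open cells not contained in $\partial Q$, in order of decreasing dimension. The resulting map misses $\operatorname{int}Q$, and its distance from $\alpha_R$ is at most $\operatorname{diam}(Q\cap\Delta)$. Project it radially from $o$ to $S^n$. A ray from $o$ which meets $H_\omega$ ends in $\operatorname{int}B_\omega$, so the projected map misses $X$. It converges uniformly to $\alpha$ as $R\to\infty$. ∎

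## 3. Systems of holes.

To treat round balls and cubes together, we work with semialgebraic sets. We use three standard facts.

- A compact semialgebraic set has a semialgebraic triangulation compatible with finitely many given semialgebraic subsets, in which a given continuous semialgebraic function is linear on simplices [Sh, Chapter II].
- Semialgebraically homeomorphic compact polyhedra are PL homeomorphic [SY].
- A proper smooth semialgebraic map to an interval, which is a submersion on each stratum of a semialgebraic Whitney stratification, has a semialgebraic trivialization preserving the strata (the *isotopy lemma*, [CS]).

A *manifold* will mean a compact semialgebraic set whose semialgebraic triangulations are PL manifolds, possibly with boundary. Its dimension is $n$ unless indicated otherwise. PL arguments are carried out in a triangulation compatible with the finitely many sets at hand. Distances between maps are uniform distances.

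**3.1 Definition.** A sequence $B_1,B_2,\dots$ of compact semialgebraic subsets of $S^n$ is an *$m$-system of holes* if the following conditions hold.

(H1) $\operatorname{diam}B_j\to0$, and there is an integer $\mu$ such that no point lies in more than $\mu$ of the $B_j$.

(H2) Each set $S^n\setminus\bigcup_{i\le j}\operatorname{int}B_i$ is a manifold with interior $S^n\setminus\bigcup_{i\le j}B_i$.

(H3) Let $F_j$ be the frontier of $B_j$. There is a continuous semialgebraic map $\Phi_j:F_j\times[-1,1]\to S^n$ with $\Phi_j(x,0)=x$ such that:

- the *core* $K_j=\Phi_j(F_j\times\{-1\})$ has dimension at most $m$;
- $\Phi_j$ maps $F_j\times(-1,1]$ injectively into $S^n\setminus K_j$;
- $\Phi_j(F_j\times[-1,0])=B_j$, and $\Phi_j(F_j\times[-1,1))$ is open;
- for $i<j$, each *line* $\Phi_j(\{x\}\times[-1,1])$ is either contained in $B_i$ or disjoint from it.

The *residual set* of the system is $S^n\setminus\bigcup_j\operatorname{int}B_j$.

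Thus each hole is a mapping cylinder neighbourhood of its core, and the lines of the cylinder respect the earlier holes. The positional characterization reads as follows. It is proved in Section 6.

**3.2 Theorem.** *If the residual set of an $m$-system of holes in $S^n$ is $m$-negligible, then it is homeomorphic to $M^n_k$, where $k=n-m-1\geq 0$.*

The next result reduces Theorem 1.5 to Theorem 3.2.

**3.3 Proposition.** *Round balls satisfying conditions (1) and (2) of Theorem 1.5 form an $m$-system of holes.*

**Proof:** Condition (H1) is given. Condition (H2) holds because the spheres $F_i$ meet transversally. We construct $\Phi=\Phi_j$, writing $F=F_j$. On $F\times[0,1]$ it is given by the isotopy lemma, applied to the spheres concentric with $F$ and close to it.

Let $L_i\subset\mathbb R^{n+1}$ be the affine hyperplane with $L_i\cap S^n=F_i$. Let $C$ be the convex hull of $B_j$, and let $D=C\cap L_j$ be its flat face. Suppose an intersection $L$ of $r\le m+1$ hyperplanes $L_i$, $i<j$, meets $C$. Since $\dim L\ge1$, it meets $B_j$. By condition (2) we have $r\le m$, and these $r$ hyperplanes meet transversally with $L_j$ at an interior point of $D$. In particular, no $m+1$ earlier hyperplanes meet in $C$.

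Consider the spherical caps in $C$ with boundary $F$, which interpolate between $B_j$ and $D$. Each $L$ as above contains a point of $\operatorname{int}D$, so it is transverse to all these caps and to $F$. The isotopy lemma now identifies $B_j$, with its subsets $B_i\cap B_j$, with the flat ball $D$ cut by the corresponding half-spaces. So it is enough to construct $\Phi$ on $F\times[-1,0]$ for $D$.

The hyperplanes cut $D$ into closed convex cells $\sigma$ of codimension at most $m$. Each $F_\sigma=\sigma\cap F$ is a manifold of dimension $\dim\sigma-1$. We define $\Phi$ on $F_\sigma\times[-1,0]$, with image $\sigma$, by induction on $\dim\sigma$.

The map is already defined on
$$Y=F_\sigma\times\{0\}\ \cup\ \partial F_\sigma\times[-1,0],$$
and it takes $Y$ onto the relative boundary of $\sigma$. Using a collar of $\partial F_\sigma$, identify $F_\sigma\times[-1,0]$ with $Y\times[0,1]$ so that $Y$ becomes $Y\times\{0\}$. Then $F_\sigma\times\{-1\}$ becomes $\partial Y\times[0,1]\cup Y\times\{1\}$. Choose $p_\sigma$ in the relative interior of $\sigma$, and put
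$$\Phi(y,s)=(1-s)\Phi(y)+sp_\sigma .$$

The new lines lie in $\sigma$ and miss all smaller cells. The part of the core in $\sigma$ is the cone from $p_\sigma$ over the part in the smaller cells, or just $p_\sigma$ if there are none. Hence the core has dimension at most $m$, and $\Phi$ is injective away from it. ∎

**3.4 Example.** Theorem 3.2 is non-vacuous for all $k<n$. Write $S^n=\mathbb R^n\cup\{\infty\}$ and let $B_1$ be the complement of an open cube. The other holes will be boxes parallel to the axes, with pairwise distinct bounding hyperplanes.

Let $N$ be what remains after finitely many holes. Take a generic grid, so fine that the triple of any grid cube meeting $N$ meets at most $n$ of those holes. Cover the $m$-skeleta of the cubes meeting $N$ by the interiors of thin boxes around their slightly shortened faces. Do this in order of increasing dimension, making each box much thinner than the previous ones. Nearest point projection to the shortened face gives (H3).

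Repeat with mesh tending to 0. The choice of grids bounds the multiplicity. The residual set misses the $m$-skeleta of all the grids, so it is $m$-negligible.

## 4. Towers of blow-downs.

**4.1 Definition.** A closed semialgebraic subset $Z$ of a manifold $N$ is *thin* if $\partial N\subset Z$ and $\dim(Z\setminus\partial N)\le m$. A continuous semialgebraic map of manifolds $f:N'\to N$ is a *blow-down* if it takes $\operatorname{int}N'$ homeomorphically onto the complement of a thin set $Z(f)$, called its *locus*.

Necessarily $f(\partial N')=Z(f)$. A composition of blow-downs is a blow-down, with $Z(fg)=Z(f)\cup f(Z(g))$.

Let $Z\subset N$ be thin, and triangulate $N$ so that $Z$ is a full subcomplex. Let $u$ be the simplexwise linear function equal to 0 at the vertices of $Z$ and to 1 at the others. The manifold $E=\{u\ge\frac12\}$ is an *exterior* of $Z$. Stretching along the join segments from $\{u=1\}$ to $Z$ gives a blow-down $\pi:E\to N$ with locus $Z$. It keeps each point in its simplex.

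**4.2 Lemma.** *Let $f:N'\to N$ be a blow-down and $\delta>0$.*

(a) *If $E$ is an exterior of $Z(f)$ in a triangulation of mesh $<\delta$, then some semialgebraic homeomorphism $N'\to E$ is $2\delta$-close to $f$.*

(b) *If $g:N''\to N$ is a blow-down with $Z(g)\subset Z(f)$, then there is a blow-down $h:N'\to N''$ with locus $g^{-1}(Z(f))$ and $d(gh,f)<\delta$.*

**Proof:** (a) The function $w=uf$ vanishes exactly on $\partial N'$. Triangulate $N'$ so that $w$ is linear on simplices. Choose a thin PL collar of $\partial N'$, and subdivide finely so that the collar coordinate $v$ is also linear on simplices. For small $s$, the sets $\{v\le s\}$ and $\{w\le s\}$ are derived neighbourhoods of $\partial N'$, so they correspond under a homeomorphism preserving each simplex. This gives a homeomorphism $N'\to\{v\ge s\}\to\{w\ge s\}$ as close to the identity as we wish. Follow it by $f:\{w\ge s\}\to\{u\ge s\}$, and then slide along the join segments onto $E$.

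(b) Take any blow-down $h_0$ onto $N''$ with locus $g^{-1}(Z(f))$. Then $gh_0$ and $f$ have the same locus. Use (a) to identify both their domains with one exterior of small mesh. ∎

**4.3 Definition.** A *tower* is an inverse sequence $S^n=N_0\leftarrow N_1\leftarrow\cdots$ of blow-downs. We write $f_{ij}:N_j\to N_i$ for its bonding maps and $Z_{ij}=Z(f_{ij})$. The tower is *dense* if, for each $i$ and each compact polyhedral pair $(P,P_0)$ with $\dim P\le m$, every continuous map $(P,P_0)\to(N_i,\partial N_i)$ can be approximated rel $P_0$ by maps with image in some $Z_{ij}$.

We will use the following elementary form of homotopy extension. Suppose $\alpha'$ is close to $\alpha$, and $\alpha'|P_0$ is joined to $\alpha|P_0$ by a short homotopy in a set $Z$. Then there is a map close to $\alpha$, equal to $\alpha$ on $P_0$, with image in $\alpha'(P)\cup Z$. We call this *correcting $\alpha'$ on $P_0$*.

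The next lemma produces all the dense towers we need.

**4.4 Lemma.** *Let $S^n=N_0\supset N_1\supset\cdots$ be manifolds whose intersection $X$ is $m$-negligible. Let $g_s:S^n\to S^n$, $s\ge1$, be continuous maps. Put $G_{rs}=g_{r+1}\circ\dots\circ g_s$, with $G_{ss}=\mathrm{id}$. Suppose that:*

1. *$g_s$ is a uniform limit of homeomorphisms preserving each of $N_0,\dots,N_{s-1}$;*
2. *$g_s$ restricts to a blow-down $N_s\to N_{s-1}$, and it maps $S^n\setminus N_s$ into the union of the locus of this blow-down and $S^n\setminus N_{s-1}$;*
3. *$\sum_sd(g_s,\mathrm{id})<\infty$, and for each $r$ the maps $G_{rs}$ converge uniformly as $s\to\infty$.*

*Then the restrictions $g_s|N_s$ form a dense tower with inverse limit homeomorphic to $X$.*

**Proof:** Let $G_{r\infty}=\lim_sG_{rs}$. The formula $x\mapsto(G_{r\infty}(x))_r$ defines a continuous map from $X$ to the inverse limit. It is injective, since $G_{r\infty}(x)\to x$ as $r\to\infty$. Any thread $(x_s)$ is a Cauchy sequence, with limit $x\in X$, and $x_r=G_{rs}(x_s)\to G_{r\infty}(x)$. So the map is also onto.

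Now let $\alpha:(P,P_0)\to(N_i,\partial N_i)$. Move it slightly to a map $\alpha_1$ into $S^n$ which takes $P_0$ outside $N_i$. By (1) and (3), there is a homeomorphism $\varphi$ which preserves $N_i$ and is close to $G_{it}$ for all large $t$. Approximate $\varphi^{-1}\alpha_1$ by a map $\beta$ which misses $X$ and still takes $P_0$ outside $N_i$.

For large $t$ the map $\beta$ misses $N_t$, and $G_{it}\beta$ is close to $\alpha$. By (2) its image lies in $Z_{it}\cup(S^n\setminus N_i)$. By (1) it takes $P_0$ outside $\operatorname{int}N_i$. Retract the part lying outside $N_i$ to $\partial N_i$, and correct on $P_0$ within $\partial N_i$. ∎

**4.5 Proposition.** *$M^n_k$ is the inverse limit of a dense tower.*

**Proof:** Put $N_{j+1}=M_j\subset\mathbb R^n\cup\{\infty\}$. These sets are manifolds, because $M_{j+1}$ is a regular neighbourhood of the $k$-skeleton in $M_j$. Let $g_1$ expand the open unit cube radially over $\mathbb R^n$ and send the rest to $\infty$.

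To define $g_{j+2}$, identify each cube of the grid of side $3^{-j}$ with $[-1,1]^n$. Let $\nu(y)$ be the $(k+1)$-st smallest of the numbers $|y_i|$. Then $M_{j+1}=M_j\cap\{\nu\ge\frac13\}$. The set $\{\nu=0\}$ is the $m$-skeleton of the dual grid. It misses $M^n_k$ for every $j$, so $M^n_k$ is $m$-negligible.

Put $\psi(t)=\max(0,\frac{3t-1}2)$ and
$$g_{j+2}(y)_i=y_i\,\frac{\psi(b_i)}{b_i},\qquad b_i=\max(|y_i|,\nu(y)),$$
with value 0 when $b_i=0$. These formulas agree on common faces of cubes. They preserve the order of the $|y_i|$ and replace $\nu$ by $\psi(\nu)$. So $g_{j+2}$ maps $\{\nu>\frac13\}$ homeomorphically onto $\{\nu>0\}$, and the rest into $\{\nu=0\}$. Replacing $\psi$ by $(1-\varepsilon)\psi+\varepsilon\,\mathrm{id}$ gives homeomorphisms preserving each cube. This verifies (1) and (2) of Lemma 4.4.

The map $g_{j+2}$ is $\frac32$-Lipschitz in the maximum norm. The only region where this needs checking is $|y_i|\le\nu$, $\nu\ge\frac13$. There the $i$-th coordinate is $y_i(\frac32-\frac1{2\nu})$, the function $\nu$ is 1-Lipschitz, and
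$$\Big(\frac32-\frac1{2\nu}\Big)+\frac{|y_i|}{2\nu^2}\le\frac32 .$$
Since $g_{j+2}$ moves points by at most $3^{-j}$, we get $d(G_{r,s+1},G_{rs})=O(2^{-s})$ for $r\ge1$. Composing with $g_1$ gives convergence for $r=0$. So (3) holds as well. ∎

## 5. Uniqueness of the limit of a dense tower.

In this section we assume $n\ge2m+2$, that is, $n\le2k$.

**5.1 Proposition.** *Any two dense towers have homeomorphic inverse limits.*

The proof is a back-and-forth argument of the kind used for projective Fraïssé limits (compare [PS] for the Menger curve). Its geometric content is Lemma 5.3. Besides general position, we use two facts from PL topology.

(P1) If a polyhedron $Z_1$ collapses to $Z_0$, then their thin derived neighbourhoods correspond under a homeomorphism supported near the closure of $Z_1\setminus Z_0$ [RS, Chapter 3]. We use this only when $Z_0$ is the boundary of the ambient manifold.

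(P2) Let $n\ge2m+2$. Two proper PL embeddings of an $m$-disc in a possibly noncompact PL $n$-manifold, which are homotopic as maps of pairs, are ambient isotopic with compact support [Hu, Chapters VI and X].

Fix a dense tower $(N_j,f_{ij})$.

**5.2 Lemma.** *Let $h:N_j\to N$ be a blow-down, and put $Z_l=Z(hf_{jl})$. If $\dim P\le m$, then any continuous map $\alpha:(P,P_0)\to(N,Z_{l_0})$ can be approximated rel $P_0$ by maps with image in some $Z_l$.*

**Proof:** We may assume $l_0=j$. Let $E$ be an exterior of $Z_j$ of small mesh. Since $2m<n$, we can push $\alpha$ off $Z_j$ while keeping $P_0$ outside $E$. Then we push it along the join segments to a map into $(E,\partial E)$.

Transfer this map to $(N_j,\partial N_j)$ by Lemma 4.2(a), apply density, and compose with $h$. We get a map $(P,P_0)\to(Z_l,Z_j)$ as close to $\alpha$ as we wish. As $Z_j$ is a fixed compact polyhedron, we can correct it on $P_0$. ∎

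**5.3 Lemma.** *Let $h:N_j\to N$ be a blow-down and $r\le m$. Let $D\subset N$ be a finite union of disjoint, properly embedded PL $r$-discs of diameter $<\delta$. Then there are $l\ge j$ and a blow-down $h':N_l\to N$ with $D\subset Z(h')$ and $d(h',hf_{jl})<2\delta$.*

**Proof:** Choose disjoint connected open neighbourhoods of the discs, of diameter $<\delta$, and let $U$ be their union. All changes to $hf_{jl}$ will be either arbitrarily small or supported in $U$. Put $Z_l=Z(hf_{jl})$.

*Step 1: homotoping $D$ into a locus.* Suppose $r<m$. By Lemma 5.2, the inclusion of $D$ is homotopic in $U$, rel $\partial D$, to a map into $Z=Z_l$ for some $l$. In this case put $Z^-=Z$ and $T=\emptyset$. Each disc of $D$ is then null-homotopic in the pair $(U,U\cap Z^-)$.

Suppose $r=m$. For large $l$, the set $Z_l\setminus\partial N$ has dimension $m$ in each component of $U$. To see this, take a PL chart $\mathbb R^m\times\mathbb R^{n-m}$ in that component, and approximate the unit disc of $\mathbb R^m$ by a map into $Z_l$. The projection of this map to $\mathbb R^m$ covers an open set.

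So we can fix $l_0$, and an $m$-simplex $\tau_0\subset Z_{l_0}\setminus\partial N$ in each component of $U$. Homotope the inclusion of $D$, in $U$ and rel $\partial D$, so that an interior subdisc of each disc goes PL homeomorphically onto its $\tau_0$, while the rest of the disc misses the barycentre of $\tau_0$. Apply Lemma 5.2 rel $\partial D$ and these subdiscs. We get a map $\alpha:D\to Z=Z_l$ with the same properties.

Triangulate $N$ finely, with $Z$, $D$ and the $\tau_0$ as subcomplexes. In the interior of each $\tau_0$ choose an $m$-simplex so near the barycentre that $\alpha$ covers it exactly once. Let $T$ be the union of these simplices. They are maximal simplices of $Z$, so $Z^-=Z\setminus\operatorname{int}T$ is thin. Shrinking $D$ to $\alpha^{-1}(T)$ shows that $D$ and $T$ are homotopic as maps of pairs into $(U,U\cap Z^-)$.

*Step 2: passing to the exterior.* By general position, a small homeomorphism of $N$ moves $D$ so that $D\cap Z=\partial D$. It suffices to prove the lemma for the moved discs.

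Subdivide finely, and let $\pi:E\to N$ be the blow-down from the exterior of $Z^-$. The sets $D'=D\cap E$ and $T'=T\cap E$ are unions of proper discs, and $\pi(D')=D$.

The homotopies of Step 1 have dimension at most $m+1$, and $(m+1)+m<n$. So they can be pushed off $Z^-$, and then along the join segments into $E$. This takes the tracks of the boundary spheres into $\partial E$. Hence, in the pair $(U\cap E,U\cap\partial E)$, the discs of $D'$ are null-homotopic if $r<m$, and homotopic to those of $T'$ if $r=m$.

Lemma 4.2(b) gives a blow-down $h_1:N_l\to E$ with locus $\partial E\cup T'$, such that $\pi h_1$ is close to $hf_{jl}$. We will find a blow-down $\theta:E\to E$ with $D'\subset Z(\theta h_1)$, which up to a small error is supported in $U$. Then $h'=\pi\theta h_1$ is as required.

*Step 3: construction of $\theta$.* If $r=m$, then (P2) gives a homeomorphism $\theta$ of $E$, supported in $U$, with $\theta(T')=D'$.

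If $r<m$, then $2(r+1)<n$, so general position turns the null-homotopies into embedded $(r+1)$-balls in $U\cap E$. The boundary of each ball is the union of a disc of $D'$ and an $r$-disc in which the ball meets $\partial E$. Let $\Gamma$ be the union of these balls. The set $\partial E\cup\Gamma$ is thin and collapses to $\partial E$. By (P1) and Lemma 4.2(a), there is a homeomorphism of $E$ onto an exterior of $\partial E\cup\Gamma$ which, up to a small error, is supported in $U$. Let $\theta$ be this homeomorphism followed by the blow-down of that exterior onto $E$. Then $Z(\theta)=\partial E\cup\Gamma\supset D'$. ∎

**5.4 Lemma.** *For any blow-down $g:A\to N_i$ and any $\varepsilon>0$, there are $l>i$ and a blow-down $h:N_l\to A$ with $d(gh,f_{il})<\varepsilon$.*

**Proof:** Triangulate $N_i$ with mesh $<\delta$ and with $Z(g)$ as a subcomplex. For $-1\le r\le m$, let $Y_r$ be the union of $\partial N_i$ and the $r$-skeleton of $Z(g)$. We construct blow-downs $h_r:N_{l_r}\to N_i$ with
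$$Y_r\subset Z(h_r),\qquad d(h_r,f_{il_r})\le5(r+1)\delta,$$
starting from $h_{-1}=f_{i,i+1}$.

Let $\pi:E\to N_i$ be the blow-down from the exterior of $Y_{r-1}$ in the barycentric subdivision. By Lemma 4.2(b), $h_{r-1}$ is $\delta$-close to $\pi\tilde h$ for some blow-down $\tilde h$ onto $E$. The set $D=Y_r\cap E$ is a disjoint union of proper $r$-discs of diameter $<\delta$, one in each $r$-simplex of $Z(g)$ not lying in $\partial N_i$. Apply Lemma 5.3 to $\tilde h$ and $D$, and compose the result with $\pi$. This is $h_r$.

Since $Y_m=Z(g)$, Lemma 4.2(b) applies to $h_m$ and $g$. For small $\delta$ it gives the required $h$. ∎

**Proof of Proposition 5.1:** We choose stages $C_0,C_2,\dots$ of the first tower, stages $C_1,C_3,\dots$ of the second, and blow-downs $h_s:C_s\to C_{s-1}$. Start with $C_0=C_1=S^n$ and $h_1=\mathrm{id}$. Given $h_s$, Lemma 5.4 provides $C_{s+1}$ and $h_{s+1}$ such that $h_sh_{s+1}$ is $\varepsilon_s$-close to the bonding map $C_{s+1}\to C_{s-1}$.

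We may choose $\varepsilon_s$ after $h_1,\dots,h_s$ are known. There are finitely many compositions of the $h_t$ and the bonding maps which start at $C_{s-1}$. Take $\varepsilon_s$ so small that each of them sends $\varepsilon_s$-close points to $2^{-s}$-close points.

For a thread $(x_s)_{s\text{ even}}$ and odd $t$, the projections of $h_s(x_s)$ to $C_t$ then converge as $s\to\infty$, uniformly in the thread. This defines a continuous map from the first inverse limit to the second. The symmetric formula defines a map back, and the same estimates show that the two are mutually inverse. This is Mioduszewski's criterion [Mi]. ∎

## 6. Completing the proof of Theorem 3.2.

Let $(B_j)$ be an $m$-system of holes with $m$-negligible residual set $X$. We construct maps $g_s$ as in Lemma 4.4 by collapsing holes to their cores.

The difficulty is condition (3) of that lemma. Collapsing a hole stretches the smaller holes that meet it, and these cannot be kept small. We keep only their radii small, where a *radius* of $B_j$ is an arc $\Phi_j(\{x\}\times[-1,0])$.

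Let $\mathcal K$ be the space of nonempty compact subsets of $S^n$ with the Hausdorff metric. Let $\mathcal A_j\subset\mathcal K$ consist of all singletons and all radii of the holes $B_l$ with $l>j$. By (H1), $\mathcal A_j$ is compact. By (H3), for $i\le j$ each of its members is contained in $B_i$ or disjoint from it.

*Squeezing one hole.* For $t\in[0,1]$ define $\Phi^t_j:B_j\to B_j$ by
$$\Phi^t_j(\Phi_j(x,\tau))=\Phi_j(x,(1-t)\tau-t).$$
A *squeeze* of $B_j$ of *width* $w\in(0,1)$ is a map $q:S^n\to S^n$ which is the identity outside the image of $\Phi_j$ and satisfies
$$q(\Phi_j(x,\tau))=\Phi_j(x,\lambda(\tau)).$$
Here $\lambda$ is a piecewise linear function equal to $-1$ on $[-1,0]$, strictly increasing on $[0,1]$, and equal to the identity on $[w,1]$.

A squeeze sends $B_j$ to $K_j$, and maps $S^n\setminus B_j$ homeomorphically onto $S^n\setminus K_j$. It is a uniform limit of homeomorphisms preserving each line. Neither a squeeze of $B_j$ nor $\Phi_j^t$ changes whether a point belongs to $B_i$, for $i<j$.

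The next lemma adapts Bing's device for shrinking null families of starlike sets, see [Dv, §8].

**6.1 Lemma.** *Let $\mathcal A\subset\mathcal K$ be compact, with each member contained in $B_j$ or disjoint from it. Let $\mathcal U\subset\mathcal K$ be an open set containing $\mathcal A$, and containing $\Phi^t_j(A)$ whenever $A\in\mathcal A$, $A\subset B_j$ and $t\in[0,1]$. Then there are squeezes $q$ of $B_j$, of arbitrarily small width, with $q(A)\in\mathcal U$ for all $A\in\mathcal A$.*

**Proof:** Regard $\tau$ as a continuous function on $S^n$, equal to 1 outside the image of $\Phi_j$. Fix a small $w$ and a large integer $p$. By compactness we can choose $w=w_0>w_1>\dots>w_p>0$ so that no member of $\mathcal A$ meets both $\{\tau\le w_{e+1}\}$ and $\{\tau\ge w_e\}$. Put $\lambda(w_e)=-(e-1)/p$ for $1\le e\le p$, and interpolate linearly with $\lambda(0)=-1$ and $\lambda(w)=w$.

If $A\subset B_j$, then $q(A)=\Phi^1_j(A)$. If $A$ misses $\{\tau\le w\}$, then $q(A)=A$.

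Any other member $A$ misses $B_j$ and meets $\{\tau\le w\}$. By compactness it is close to a member $A_0\subset F_j$, uniformly as $w\to0$. The oscillation of $\lambda\circ\tau$ on $A$ is at most $2/p+\max_A\tau$. Hence $q(A)$ is close to $\Phi^t_j(A_0)$ for some $t$, uniformly as $w\to0$ and $p\to\infty$. The sets $\Phi_j^t(A_0)$ form a compact subset of $\mathcal U$, so the lemma follows. ∎

*Squeezing many holes.*

**6.2 Lemma.** *Let $i\ge0$ and $\eta>0$, and let $G$ be a continuous map of $S^n$ to a metric space. There are arbitrarily large $l$ with the following property. One can choose squeezes $q_j$ of $B_j$, for $i<j\le l$, of arbitrarily small widths, so that $g=q_{i+1}\circ\dots\circ q_l$ satisfies*
$$\operatorname{diam}Gg(A)<\eta\quad\text{for all }A\in\mathcal A_l .$$

**Proof:** A *chain* is a map $\Phi^{t_1}_{j_1}\circ\dots\circ\Phi^{t_r}_{j_r}$ with $i<j_1<\dots<j_r$, considered on $B_{j_1}\cap\dots\cap B_{j_r}$. The empty chain is the identity of $S^n$. Chains with indices below a given bound are uniformly equicontinuous.

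For $j\ge i$, let $\mathcal U_j$ be the set of $A\in\mathcal K$ such that $\operatorname{diam}G\gamma(A)<\eta$ for every chain $\gamma$ with indices $\le j$ whose domain contains $A$. Since the parameters range over compact sets, $\mathcal U_j$ is open.

Choose $i=l_0<l_1<\dots<l_\mu=l$ as follows. Given $l_{e-1}$, take $\rho_e>0$ such that all sets of diameter $<\rho_e$ belong to $\mathcal U_{l_{e-1}}$. Then take $l_e$ so large that $\operatorname{diam}B_j<\rho_e/(2\mu+1)$ for $j>l_e$.

**Claim.** *$\mathcal A_l\subset\mathcal U_l$.*

Singletons clearly lie in $\mathcal U_l$. Let $A\in\mathcal A_l$ be a radius, and let $\gamma$ be a chain with indices $\le l$ defined on $A$. Since $A$ also lies in a hole of index $>l$, condition (H1) shows that $\gamma$ has at most $\mu-1$ factors. So one of the $\mu$ intervals $(l_{e-1},l_e]$ contains no index of $\gamma$.

The factors with indices $>l_e$ act first. Each moves points by less than $\rho_e/(2\mu+1)$, so together they take $A$ to a set of diameter $<\rho_e$. This set belongs to $\mathcal U_{l_{e-1}}$, and the remaining factors have indices $\le l_{e-1}$. Hence $\operatorname{diam}G\gamma(A)<\eta$, which proves the claim.

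If $A\in\mathcal U_j$ with $j>i$, then $A\in\mathcal U_{j-1}$. If moreover $A\subset B_j$, then $\Phi^t_j(A)\in\mathcal U_{j-1}$ for all $t$.

We now choose $q_l,q_{l-1},\dots,q_{i+1}$ in this order. Suppose the compact family $q_{j+1}\cdots q_l(\mathcal A_l)$ lies in $\mathcal U_j$. Its members are still contained in $B_j$ or disjoint from it. So Lemma 6.1 gives a squeeze $q_j$ taking this family into $\mathcal U_{j-1}$. At the end we have $g(\mathcal A_l)\subset\mathcal U_i$, as required. ∎

**6.3 Lemma.** *Let $G$ be a continuous map of $S^n$ to a metric space, with $\operatorname{diam}G(A)<\varepsilon$ for all $A\in\mathcal A_i$. Fix $l>i$. If the squeezes in $g=q_{i+1}\circ\dots\circ q_l$ have sufficiently small widths, then $d(Gg,G)<\mu\varepsilon$.*

**Proof:** Otherwise there is a sequence of such compositions, with widths tending to 0, and of points $x$ with $d(Gg(x),G(x))\ge\mu\varepsilon$. Pass to a subsequence along which $q_{j+1}\cdots q_l(x)$ converges to a point $x_j$, for each $i\le j\le l$.

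For each $j>i$, either $x_{j-1}=x_j$, or these two points lie on one radius of $B_j$. In the second case $x_j\in B_j$. Radii of later holes do not enter or leave $B_j$, so then $x_l\in B_j$ as well. By (H1), the second case occurs at most $\mu$ times. Thus $d(G(x_i),G(x_l))<\mu\varepsilon$, a contradiction. ∎

**6.4 Proposition.** *$X$ is the inverse limit of a dense tower.*

**Proof:** We choose $0=j_0<j_1<\cdots$ and compositions of squeezes $g_s=q_{j_{s-1}+1}\circ\dots\circ q_{j_s}$. In the notation of Lemma 4.4, we require for $s\ge1$ and $r\le s$ that
$$\operatorname{diam}G_{rs}(A)<2^{-s}\quad\text{for }A\in\mathcal A_{j_s},\qquad\qquad d(G_{r,s+1},G_{rs})<\mu2^{-s}.$$

Suppose $g_1,\dots,g_s$ have been chosen, where $s\ge0$. Apply Lemma 6.2 with $i=j_s$, $\eta=2^{-s-1}$ and $G=(G_{0s},\dots,G_{ss})$, using the maximum metric on the target. Take $j_{s+1}=l$ so large that all later holes have diameter $<2^{-s-1}$. This gives the first inequality for $s+1$. For $s\ge1$ and sufficiently small widths, Lemma 6.3 gives the second inequality for $s$.

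Put $N_s=S^n\setminus\bigcup_{j\le j_s}\operatorname{int}B_j$. Conditions (1) and (2) of Lemma 4.4 follow from (H2) and the properties of squeezes listed above. Condition (3) follows from the second inequality, whose case $r=s$ bounds $d(g_{s+1},\mathrm{id})$. ∎

**Proof of Theorem 3.2:** If $n\le2k$, combine Propositions 4.5, 5.1 and 6.4.

If $n\ge2k+1$, we use Bestvina's theorem [Be]. It says that a compactum is homeomorphic to $\mu^k\cong M^n_k$ if it has dimension at most $k$, is $(k-1)$-connected and locally $(k-1)$-connected, and any two maps of the $k$-disc into it can be approximated by maps with disjoint images.

Since $X$ is $m$-negligible, $H_i(U,U\setminus X)=0$ for all open $U\subset S^n$ and $i\le m$. Alexander duality and Alexandroff's cohomological description of dimension give $\dim X\le k$.

Since $k+m<n$, a map of a $k$-dimensional polyhedron can be pushed off the locus of a blow-down. It can therefore be lifted approximately, extending any given lift on a subpolyhedron. Iterating with rapidly decreasing errors, we obtain the same lifting property for the projections $X\to N_s$ of the tower from Proposition 6.4.

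The case $s=0$ shows that $X$ is $(k-1)$-connected. For large $s$ the fibres of $X\to N_s$ are small. Lifting small discs from $N_s$ therefore shows that $X$ is locally $(k-1)$-connected. Finally, two singular $k$-discs in $X$ can be projected to $N_s$, separated there since $n>2k$, and lifted back. ∎

With Propositions 3.3 and 2.1, this also proves Theorems 1.5 and 1.3.

**6.5 Question.** Is $M^n_k$ the boundary of a word-hyperbolic group when $k\ge4$ and $k+2\le n\le2k$?
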